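\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\D{{\mathbb D}}
\def\X{{\mathbb X}}
\def\<{\langle}
\def\>{\rangle}
\def\osc{\mathop{\rm osc}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A speed measure for the stochastic heat equation with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parindent 0pt

{\textbf{Abstract.}}
We study the law of $(u(T,x_1),\ldots,u(T,x_d))$, where $u$ solves the stochastic heat equation with space-time white noise and a diffusion coefficient $\sigma(u)$ which is bounded and bounded away from zero. We prove that the density has the form $h(z)w(z_1)\cdots w(z_d)$. Here $w$ is a Muckenhoupt weight on the real line, the same for all times, points, initial conditions and drifts, and $h$ is H\"older continuous with Gaussian upper and lower bounds. None of the constants depends on the regularity of $\sigma$. Consequently, when $\sigma$ is merely Borel measurable, every solution obtained as a limit of regularized equations has such a density at every positive time. On the real line we obtain estimates of Aronson type which are uniform in time.

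\medskip

\tableofcontents

\section{Introduction}

Consider the stochastic heat equation of Walsh \cite{W},
\begin{equation}
\partial_t u=\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad 0<\lambda\leq\sigma^2\leq\Lambda, \label{I1}
\end{equation}
where $\dot W$ is a space-time white noise, and set $U=(u(T,x_1),\ldots,u(T,x_d))$. When the coefficients are regular, the law of $U$ is well understood thanks to Malliavin calculus. It has a density (Pardoux and Zhang \cite{PZ}, for $d=1$), the density is smooth (Bally and Pardoux \cite{BP}; see also \cite{CHN}), and it satisfies Gaussian bounds \cite{KH,DKN,NQ}. All these estimates involve derivatives of $\sigma$.

\smallskip

For less regular coefficients one follows an idea of Fournier and Printems \cite{FP} and freezes $\sigma(u)$ on $[T-\varepsilon,T]$. This produces a conditionally Gaussian vector $U_\varepsilon$ with standard deviation of order $\varepsilon^{1/4}$. If $\varpi$ is the modulus of continuity of $\sigma$, then $|U-U_\varepsilon|$ is roughly $\varepsilon^{1/4}\varpi(\varepsilon^{1/4})$, and one obtains a density provided the relative error $\varpi(\varepsilon^{1/4})$ decays fast enough. The interpolation criterion of Bally and Caramellino \cite{BC} shows that $\varpi(r)\leq|\ln r|^{-2-\delta}$, with $\delta>0$, is sufficient for every $d$. Related arguments in Besov spaces are given in \cite{DR,SS}. But if $\sigma$ is only measurable, the relative error need not be small, and this method gives no information.

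\smallskip

Finite dimensional theory suggests what one should look for. The transition density of the scalar diffusion $dX_t=\sigma(X_t)dB_t$ is as irregular as $\sigma$. However it becomes continuous, with Gaussian bounds, once the Lebesgue measure is replaced by the speed measure $\sigma^{-2}(z)dz$. In higher dimension the speed measure is replaced by a weight which is not explicit: see Bauman \cite{Ba}, Fabes and Stroock \cite{FS} and Escauriaza \cite{Es}. These results rest on the Aleksandrov maximum principle and on the Harnack inequality of Krylov and Safonov, whose constants depend on the dimension. They do not apply to (\ref{I1}), because the state space is infinite dimensional and $t\mapsto u(t,x)$ is neither a Markov process nor a semimartingale.

\smallskip

We prove here that (\ref{I1}) has a speed measure all the same, and that this measure lives on the real line. Theorem \ref{main} says that the density of $U$ is
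\begin{equation}
p(z)=h(z)\,w(z_1)\cdots w(z_d). \label{I2}
\end{equation}
The weight $w$ is determined by $\sigma$ and satisfies a reverse H\"older inequality. The function $h$ is H\"older continuous and has Gaussian upper and lower bounds. The coefficient $\sigma$ enters the constants through $\lambda$ and $\Lambda$ only. So, up to H\"older factors, a single function of one variable carries the irregularity of all these laws. The weight cannot be omitted, since $p$ itself has no modulus of continuity controlled by $\lambda$ and $\Lambda$ (Section \ref{sect-example}).

\smallskip

The estimates are proved for Lipschitz coefficients and then pass to the limit. For arbitrary Borel $\sigma$ as in (\ref{I1}) and bounded Borel $b$, we obtain solutions for which (\ref{I2}) holds at every time and for every choice of the points (Theorem \ref{borel}). In particular the law of $U$ is equivalent to the Lebesgue measure and its density is in $L^q$ for some $q>1$. Corollary \ref{aronson} gives the analogue of Escauriaza's bounds, for all $t>0$.

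\smallskip

There is one limitation. We do not prove uniqueness in law for Borel $\sigma$. Theorem \ref{borel} concerns the limits of regularized equations, like the ``good solutions'' of \cite{CEF}, whereas the absolute continuity result of \cite{BC} holds for any solution. The distinction disappears whenever uniqueness in law is known. Han \cite{H} has recently proved it on the circle for H\"older continuous $\sigma$ of any positive order.

\smallskip

The proof has three parts. First we establish a Harnack inequality for $\P(u(t,x)\in E)$, as a function of the initial condition and of $t$, uniformly over small Borel sets $E$. To this end we zoom in on the point $(t,x)$ and show that each change of scale preserves a cone of positive functionals. The regularity of $\sigma$ drops out because the mean distance between two solutions is a subsolution of the heat equation, a property which underlies the coupling of Mueller \cite{Mu}. We combine it with a feedback control as in \cite{HMS,KS,H}. Invariant cones are borrowed from the theory of transfer operators, see \cite{Li}. Next we give an entropy bound at \emph{some} time in $[1,2]$. It uses conditionally Gaussian approximations, as in \cite{FP,BC}, but their variance is predicted from past averages of $\sigma^2(u)$, and Plancherel's identity replaces the continuity of $\sigma$. The Harnack inequality carries this bound to every time and every scale. Finally we show that the $d$ points decouple at small scales, and this gives the product in (\ref{I2}).

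\smallskip

The results are stated in Section \ref{sect-results}. The three parts of the proof occupy Sections \ref{sect-harnack}, \ref{sect-weight} and \ref{sect-joint}. The Appendix contains the estimate for the distance between two solutions and an example of an oscillating weight.

\section{The speed measure}

\subsection{Notation and main results}
\label{sect-results}

We fix $0<\lambda\leq\Lambda$ and we denote by $\mathcal S$ the set of Lipschitz functions $\sigma:\R\to(0,\infty)$ with $\lambda\leq\sigma^2\leq\Lambda$. A constant is \emph{universal} if it depends on $\lambda$ and $\Lambda$ only. Unless otherwise stated, constants are universal, apart from the parameters shown as subscripts. We write $a\asymp a'$ if $C^{-1}a'\leq a\leq Ca'$. We set $I(z,r)=(z-r,z+r)$, $|E|$ is the Lebesgue measure of $E$, and $w(E)=\int_Ew$.

\smallskip

The space variable runs in $\D$, which is either $\R$, or $[0,1]$ with Neumann or periodic boundary conditions. The corresponding heat kernel is $G^\D_t(x,y)$, and $G_t(y)=(4\pi t)^{-1/2}e^{-y^2/4t}$. Let $b$ be a bounded Borel function and let $u_0$ be bounded and continuous (with $u_0(0)=u_0(1)$ in the periodic case). A solution to (\ref{I1}) is a continuous adapted field, on some filtered space carrying a white noise $W$, such that
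\begin{equation}
u(t,x)=G^\D_tu_0(x)+\int_0^t\!\!\int_\D G^\D_{t-s}(x,y)\big(b(u(s,y))dyds+\sigma(u(s,y))W(ds,dy)\big). \label{mild}
\end{equation}

Let $\X$ be the space of continuous functions on $\R$ with at most linear growth. For $\sigma\in\mathcal S$ and $f\in\X$ we denote by $v^f$ the solution with $\D=\R$, $b=0$ and initial condition $f$. It exists, it is pathwise unique and it is a Markov process in $\X$ (see \cite{W,Sh}). Real numbers are identified with constant functions. The \emph{speed measure} of $\sigma$ is
\begin{equation}
\mu(E)=\int_\R\P(v^c(1,0)\in E)\,dc. \label{speed}
\end{equation}
If $\sigma$ is constant then $\mu$ is the Lebesgue measure.

\begin{theorem}
\label{main}
There exist universal $q>1$ and $\alpha\in(0,1)$ such that the following holds for every $\sigma\in\mathcal S$.

i) One has $\mu(dz)=w(z)dz$ and, for $z\in\R$, $0<r\leq1$ and $I=I(z,r)$,
\begin{equation}
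w(I(z,1))\asymp1,\qquad w(I(z,2r))\leq Cw(I),\qquad \Big(\frac1{|I|}\int_Iw^q\Big)^{1/q}\leq C\,\frac{w(I)}{|I|}, \label{RH}
\end{equation}
with universal constants.

ii) Let $u$ be a solution to (\ref{mild}), let $T>0$ and let $x_1<\cdots<x_d$ be interior points of $\D$. Then $U=(u(T,x_1),\ldots,u(T,x_d))$ has the density $p(z)=h(z)\prod_{i=1}^dw(z_i)$, where
\begin{equation}
\frac1Ce^{-C|z|^2}\leq h(z)\leq Ce^{-|z|^2/C},\qquad |h(z)-h(z')|\leq C|z-z'|^\alpha,\qquad z,z'\in\R^d. \label{hb}
\end{equation}
Here $C$ depends only on $\lambda,\Lambda,\|b\|_\infty,\|u_0\|_\infty,\D,x_1,\ldots,x_d$ and $T$, and it is locally bounded in $T\in(0,\infty)$.
\end{theorem}

\begin{remark}
\label{rem}
By (\ref{RH}), every interval has positive weight, and $w(E)\leq C(|E|/|I|)^{1-1/q}w(I)$ for $E\subset I$. So $\{w=0\}$ has no density point and $w>0$ almost everywhere. Hence the law of $U$ is equivalent to the Lebesgue measure. Summing over unit cubes one also gets $\|p\|_{L^q(\R^d)}\leq C$.
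\end{remark}

Now let $\sigma:\R\to(0,\infty)$ be a Borel function with $\lambda\leq\sigma^2\leq\Lambda$. We take $\sigma_n\in\mathcal S$ and Lipschitz functions $b_n$, with $\|b_n\|_\infty\leq\|b\|_\infty$, such that $\sigma_n\to\sigma$ and $b_n\to b$ almost everywhere. Let $u_n$ be the corresponding solutions starting from $u_0$. A limit in law of a subsequence of $(u_n)$, for locally uniform convergence, is called a \emph{limit solution}.

\begin{theorem}
\label{borel}
The laws of $u_n$ are tight and every limit solution $u$ solves (\ref{mild}) with coefficients $\sigma$ and $b$. Moreover there exists a weight $w$ satisfying (\ref{RH}) such that Theorem \ref{main} ii) holds for $u$, for every $T$, $d$ and $x_1,\ldots,x_d$. One may take for $w$ any weak limit point of the weights of $\sigma_n$ along the subsequence which defines $u$.
\end{theorem}

The time $1$ in (\ref{speed}) is arbitrary. Sending it to infinity we obtain a weight which works at all scales.

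\begin{corollary}
\label{aronson}
Let $\sigma\in\mathcal S$ and let $p_t(c,\cdot)$ be the density of $v^c(t,0)$. There exists a weight $\bar w$, satisfying the last two inequalities in (\ref{RH}) for all $r>0$, such that
\begin{equation*}
\frac{\bar w(z)}{C\,\bar w(I(z,t^{1/4}))}\,e^{-C|z-c|^2/\sqrt t}\leq p_t(c,z)\leq\frac{C\,\bar w(z)}{\bar w(I(z,t^{1/4}))}\,e^{-|z-c|^2/(C\sqrt t)}
\end{equation*}
for every $t>0$, $c\in\R$ and almost every $z$, with $C$ universal. For bounded Borel sets $E,E'$ with $|E'|>0$,
\begin{equation*}
\lim_{t\to\infty}\frac{\P(v^c(t,0)\in E)}{\P(v^c(t,0)\in E')}=\frac{\bar w(E)}{\bar w(E')}.
\end{equation*}
\end{corollary}

Theorem \ref{main} i) is proved in Section \ref{sect-weight} and the other statements in Section \ref{sect-joint}.

\subsection{Preliminary estimates}

For $f\in\X$, $\rho>0$ and $z\in\R$ we define
\begin{equation*}
\<f\>=\frac12\int f(y)e^{-|y|}dy,\quad \|f\|=\<|f|\>,\quad \osc f=\|f-\<f\>\|,\quad S_{\rho,z}f(y)=\frac{f(\rho^2y)-z}{\rho}.
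\end{equation*}
The process $t\mapsto S_{\rho,z}v^f(\rho^4t)$ solves the same equation as $v^f$, with a new white noise and with the coefficient $\sigma(z+\rho\,\cdot)$, which is again in $\mathcal S$. We refer to this as scaling.

\smallskip

Suppose that, for each $y$, $X(y)$ is a stochastic integral whose bracket is bounded by a constant $s^2$. Then $X(y)$ has Gaussian tails and, by Jensen's inequality,
\begin{equation}
\E e^{p\|X\|}\leq\sup_y\E e^{p|X(y)|}\leq2e^{p^2s^2/2},\qquad p>0. \label{subg}
\end{equation}

Let $\nu,\nu'$ be probability measures with relative entropy $H=H(\nu|\nu')$. Recall that $\int(\sqrt{d\nu}-\sqrt{d\nu'})^2\leq H$ and that $\nu(d\nu/d\nu'>e^s)\leq(H+1)/s$ for $s>0$. So Schwarz's inequality gives
\begin{align}
|\nu(\Phi)-\nu'(\Phi)|&\leq\sqrt H\,\big(\nu(\Phi^2)^{1/2}+\nu'(\Phi^2)^{1/2}\big), \label{E1}\\
\nu(\Phi)&\leq e^s\nu'(\Phi)+\nu(\Phi^2)^{1/2}\sqrt{(H+1)/s}\qquad\text{if }\Phi\geq0. \label{E2}
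\end{align}

Our last tool is proved in Section \ref{sect-L1}. We denote by $B$ an auxiliary Brownian motion with generator $\partial_y^2$ and by $\mathbf E$ its expectation.

\begin{lemma}
\label{L1}
Let $J$ be a bounded open interval, $c\geq0$ a bounded deterministic function, and $F,\gamma$ bounded predictable fields. Let $D$ be continuous and adapted on $[t_0,t_1]\times\bar J$, with bounded second moments, and suppose that
\begin{equation}
\partial_tD=\partial_y^2D-cD+F+\gamma D\dot W \label{lin}
\end{equation}
in the weak sense in $(t_0,t_1)\times J$. Set $\bar D=\E(|D|\mid\mathcal F_{t_0})$. Then
\begin{equation*}
\bar D(t,y)\leq\mathbf E\Big(e^{-\int_\tau^tc(s,X_s)ds}\,\bar D(\tau,X_\tau)\Big)+(t-t_0)\|F\|_\infty,
\end{equation*}
where $X_s=y+B_{t-s}$ and $\tau=t_0\vee\sup\{s\leq t:X_s\notin J\}$.
\end{lemma}

If (\ref{lin}) holds on $\R$ and $\bar D$ has linear growth, we may let $J\uparrow\R$ and take $\tau=t_0$. We will use the lemma for $D=v-v'$ and $\gamma=1_{\{D\neq0\}}(\sigma(v)-\sigma(v'))/D$. The point is that the conclusion does not involve $\gamma$.

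\section{Harnack inequalities}
\label{sect-harnack}

In this section $\sigma\in\mathcal S$.

\subsection{One change of scale}

We first construct a Lyapunov function. For $t\in[\frac12,1]$ one has $G_t(y)+|G_t'(y)|\leq Ce^{-|y|}$, and so
\begin{equation}
|G_tf(y)|+|\partial_yG_tf(y)|\leq Ce^{|y|}\|f\|. \label{heat}
\end{equation}
Let $\varepsilon\leq\frac12$ and $\bar g=S_{\varepsilon,0}G_tf$. Applying (\ref{heat}) to $f-\<f\>$ we find a constant $C_1\geq1$ such that
\begin{equation*}
\osc\bar g\leq2\|\bar g-\bar g(0)\|\leq C_1\varepsilon\osc f,\qquad |\varepsilon\<\bar g\>-\<f\>|\leq C_1\osc f.
\end{equation*}
In particular $|\<\bar g\>|\geq2|\<f\>|-2C_1\osc f$. We define
\begin{equation*}
\beta=2C_1+2,\qquad \varepsilon_0=\frac1{\beta C_1},\qquad V(f)=\exp\big(\beta\osc f-|\<f\>|\big).
\end{equation*}
Since $\|f\|\leq\osc f+|\<f\>|$, we obtain, for $\varepsilon\leq\varepsilon_0$ and $t\in[\frac12,1]$,
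\begin{equation}
V(S_{\varepsilon,0}G_tf)\leq V(f)e^{-\|f\|},\qquad\text{and also}\qquad V(f')\leq V(f)e^{3\beta\|f-f'\|}. \label{V1}
\end{equation}

From now on $\varepsilon\in[\varepsilon_0^2,\varepsilon_0]$ and $t=1-\varepsilon^4$. For $\Phi:\X\to\R$ we set
\begin{equation*}
Q\Phi(f)=\E\Phi(g^f)\qquad\text{with}\qquad g^f=S_{\varepsilon,0}v^f(t).
\end{equation*}
The estimates for $Q$ will be uniform in $\varepsilon$ and $\sigma$. By (\ref{V1}) and (\ref{subg}),
\begin{equation}
(\E V(g^f)^p)^{1/p}\leq C_pV(f)e^{-\|f\|},\qquad p\geq1. \label{V2}
\end{equation}

\begin{lemma}
\label{coupling}
Let $f,f'\in\X$, $\delta=\|f-f'\|$ and $\eta\in(0,1)$. One may construct a random element $g'$ of $\X$, on the same space as $g^f$, such that
\begin{equation*}
\E\|g^f-g'\|\leq\eta\delta,\qquad (\E V(g')^2)^{1/2}\leq Ce^{C\delta}V(f),
\end{equation*}
and the relative entropy of the law of $g'$ with respect to that of $g^{f'}$ is at most $C_\eta\delta^{2/3}(1+\delta)^{4/3}$.
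\end{lemma}

\textbf{Proof}. Let $R\geq1$ and $c(s,y)=R\,1_{[1/2,1]}(s)1_{[-R,R]}(y)$. Let $v=v^f$, and let $v'$ solve the same equation with the same noise, with initial condition $f'$ and with the additional drift $c(v-v')$. We take $g'=S_{\varepsilon,0}v'(t)$. The difference $D=v-v'$ solves (\ref{lin}) with $F=0$. By Lemma \ref{L1} and (\ref{heat}),
\begin{equation}
\E|D(s,y)|\leq C\delta e^{|y|},\qquad \tfrac12\leq s\leq t. \label{D1}
\end{equation}
We use Lemma \ref{L1} again, on $[\frac12,t]$. With $B^*=\sup_{s\leq1}|B_s|$ this gives
\begin{equation*}
\E|D(t,\varepsilon^2y)|\leq C\delta e^{|y|/4}\,\mathbf E\big(e^{B^*}(e^{-R/4}+1_{\{|y|+B^*>R\}})\big).
\end{equation*}
We integrate against $e^{-|y|}dy$. By dominated convergence the first assertion holds for a sufficiently large $R=R(\eta)$.

Let $\Gamma$ be the fundamental solution of $\partial_s-\partial_y^2+c$. Since $0\leq\Gamma\leq G$, the mild form of the equation for $D$ reads $D=D^0+X$, where $|D^0(s,y)|\leq C\delta e^{|y|}$ for $s\geq\frac12$ and $X(s,y)$ is a stochastic integral with bracket at most $\Lambda$. These bounds do not depend on $R$. So the second assertion follows from (\ref{V1}), (\ref{V2}) and (\ref{subg}).

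The same decomposition shows that $D$ has uniform Gaussian tails on the support of $c$. Hence $cD/\sigma(v')$ satisfies Novikov's condition on short time intervals, and Girsanov's theorem removes the drift of $v'$. Under the new probability $v'$ has the law of $v^{f'}$. The relative entropy is therefore at most $\frac1{2\lambda}\int\!\!\int c^2\,\E D^2$. We conclude by (\ref{D1}), because on the support of $c$
\begin{equation*}
\E D^2\leq(\E|D|)^{2/3}(\E D^4)^{1/3}\leq C_R\,\delta^{2/3}(1+\delta)^{4/3}.\qquad\square
\end{equation*}

We introduce the weighted norm and seminorm
\begin{equation*}
|\Phi|_0=\sup_f\frac{|\Phi(f)|}{V(f)},\qquad |\Phi|_1=\sup_{f\neq f'}\frac{|\Phi(f)-\Phi(f')|}{(V(f)+V(f'))\|f-f'\|^{1/3}}.
\end{equation*}

\begin{proposition}
\label{step}
Let $|\Phi|_0+|\Phi|_1<\infty$ and $\eta,K>0$. Then

a) $|Q\Phi(f)|\leq C|\Phi|_0V(f)e^{-\|f\|}$;

b) $|Q\Phi|_1\leq\eta|\Phi|_1+C_\eta|\Phi|_0$;

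c) if $\Phi\geq0$ and $\|f\|,\|f'\|\leq K$, then $Q\Phi(f)\leq\eta(|\Phi|_0+|\Phi|_1)+C_{\eta,K}\,Q\Phi(f')$.
\end{proposition}

\textbf{Proof}. a) follows from (\ref{V2}). Take $g'$ from Lemma \ref{coupling}, with a parameter $\eta'$. By Schwarz's inequality,
\begin{equation}
|Q\Phi(f)-\E\Phi(g')|\leq Ce^{C\delta}|\Phi|_1V(f)(\eta'\delta)^{1/3}. \label{c1}
\end{equation}
If $\delta\leq1$ then (\ref{E1}) gives $|\E\Phi(g')-Q\Phi(f')|\leq C_{\eta'}\delta^{1/3}|\Phi|_0(V(f)+V(f'))$. We choose $\eta'$ small and obtain the bound b) for such pairs. The pairs with $\delta>1$ are covered by a).

In c) we have $\delta\leq2K$, and we choose $\eta'$ so that the right hand side of (\ref{c1}) is at most $\eta|\Phi|_1$. By (\ref{E2}), $\E\Phi(g')\leq e^sQ\Phi(f')+C_{\eta',K}|\Phi|_0s^{-1/2}$. It remains to take $s$ large. $\square$

\subsection{An invariant cone}

By (\ref{subg}) there is a universal $K_0\geq2$ such that $\P(\|g^0\|\leq K_0-1)\geq\frac12$. We define
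\begin{equation*}
\Theta(f)=1\wedge(K_0-\|f\|)_+,\qquad \Xi(f)=e^{-|\<f\>|},\qquad m(\Phi)=\inf_{\|f\|\leq K_0}\Phi(f).
\end{equation*}
The quantities $|\cdot|_0$ and $|\cdot|_1$ are finite for $V$, $\Xi$ and $\Theta$. Indeed $\ln V$ and $\ln\Xi$ are Lipschitz, $\Xi\leq V$, and $\Theta$ is Lipschitz with bounded support. Since $Q\Theta(0)\geq\frac12$, Proposition \ref{step} c) yields constants $c_K>0$ such that
\begin{equation}
Q\Theta(f)\geq c_K\qquad\text{if }\|f\|\leq K. \label{low}
\end{equation}
We put $c_*=c_{K_0}$. Every $\Phi\geq0$ satisfies $\Phi\geq m(\Phi)\Theta$, so that
\begin{equation}
m(Q\Phi)\geq c_*m(\Phi). \label{low2}
\end{equation}

We use b) with $\eta=c_*/8$, we fix $\theta\in(0,1]$ with $\theta C_\eta\leq c_*/8$, and we define
\begin{equation*}
N(\Phi)=|\Phi|_0+\theta|\Phi|_1,\qquad \mathcal C_A=\{\Phi\geq0:\ N(\Phi)\leq A\,m(\Phi)\}.
\end{equation*}
The set $\mathcal C_A$ is described by linear inequalities, each involving finitely many values of $\Phi$. So it is stable under positive mixtures and under finite pointwise limits. For $\Phi\in\mathcal C_A$ one has
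\begin{equation}
m(\Phi)\Theta\leq\Phi\leq A\,m(\Phi)V,\qquad m(\Phi)\leq\Phi(0)\leq N(\Phi). \label{sand}
\end{equation}

\begin{proposition}
\label{cone}
There exist universal constants $A_0\leq A_1$ such that

i) $V,\Xi\in\mathcal C_{A_0}$, and $Q\,\mathcal C_{2A}\subset\mathcal C_A$ for every $A\geq A_0$;

ii) if $\Phi\in\mathcal C_{A_0}$ and $c\in[-1,1]$, then $(Q\Phi)(\cdot+c)\in\mathcal C_{A_1}$.
\end{proposition}

\textbf{Proof}. i) Let $\Phi\geq0$. By the choice of $\theta$ we have $\theta|Q\Phi|_1\leq\frac{c_*}8N(\Phi)$. By a) there exists $K\geq K_0$ such that $Q\Phi(f)\leq\frac{c_*}8N(\Phi)V(f)$ for $\|f\|>K$. If $\|f\|\leq K$ then $V(f)\geq e^{-K}$. In this case we use c) with $\eta=\theta e^{-K}c_*/8$ and we take the infimum over $\|f'\|\leq K_0$. Altogether
\begin{equation*}
N(Q\Phi)\leq\frac{c_*}4N(\Phi)+C_2\,m(Q\Phi).
\end{equation*}
If $\Phi\in\mathcal C_{2A}$, then (\ref{low2}) bounds the right hand side by $(A/2+C_2)m(Q\Phi)$. So we take $A_0\geq2C_2$, large enough for $\mathcal C_{A_0}$ to contain $V$ and $\Xi$.

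ii) Let $\widetilde\Phi=(Q\Phi)(\cdot+c)$. Since $V(f+c)\leq eV(f)$, we have $N(\widetilde\Phi)\leq eN(Q\Phi)\leq CN(\Phi)\leq CA_0m(\Phi)$. And (\ref{low}) gives $m(\widetilde\Phi)\geq c_{K_0+1}m(\Phi)$. $\square$

\smallskip

In what follows $\mathcal C=\mathcal C_{A_1}$.

\subsection{Iteration over the scales}

We fix $z\in\R$ and we put $\rho_k=\varepsilon_0^k$. Let $Q_k=Q_{k,z}$ be the operator $Q$ associated to $\varepsilon=\varepsilon_0$ and to the coefficient $\sigma(z+\rho_k\,\cdot)$. By scaling,
\begin{equation}
\E\Phi\big(S_{\rho_{k+1},z}v^f(\rho_k^4-\rho_{k+1}^4)\big)=Q_k\Phi(S_{\rho_k,z}f). \label{Qk}
\end{equation}
We define the positive linear functionals $\ell_k$ and the numbers $M_k$ by
\begin{equation*}
\ell_k(\Phi)=\int_\R Q_0\cdots Q_{k-1}\Phi(c)\,dc,\qquad M_k=M_k(z)=\ell_k(V).
\end{equation*}
A \emph{chain of length $n$ at $z$} is a sequence $(\Psi_k)_{0\leq k\leq n}$ such that $\Psi_n\in\mathcal C$, $\ell_n(\Psi_n)=1$ and $\Psi_k=Q_k\Psi_{k+1}$. Then $\Psi_k\in\mathcal C$ and $\ell_k(\Psi_k)=1$ for every $k$. The next result says that all chains have the same size, and that a chain forgets its last term.

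\begin{proposition}
\label{chains}
i) One has $M_0=2$ and $M_{k+1}\asymp M_k\asymp\ell_k(\Theta)$. For $\Phi\in\mathcal C$,
\begin{equation}
\ell_k(\Phi)\asymp M_k\,m(\Phi)\asymp M_k\,\Phi(0)\asymp M_k\,N(\Phi). \label{size}
\end{equation}

ii) There exists a universal $\delta_*\in(0,1)$ such that any two chains of length $n$ at $z$ satisfy
\begin{equation*}
N(\Psi_k-\Psi_k')\leq C(1-\delta_*)^{n-k}M_k^{-1},\qquad 0\leq k\leq n.
\end{equation*}
\end{proposition}

\textbf{Proof}. i) By (\ref{V2}) and (\ref{low}) we have $Q_kV\leq\frac{c_*}2V+CQ_k\Theta$ and $Q_k\Theta\geq c_*\Theta$. We apply $\ell_k$ and get
\begin{equation*}
\frac{M_{k+1}}{\ell_{k+1}(\Theta)}\leq\frac12\,\frac{M_k}{\ell_k(\Theta)}+C.
\end{equation*}
Since $M_0=2\leq\ell_0(\Theta)$ and $\Theta\leq CV$, it follows that $M_k\asymp\ell_k(\Theta)$. Moreover $M_{k+1}\leq CM_k$ and $\ell_{k+1}(\Theta)\geq c_*\ell_k(\Theta)$, so $M_{k+1}\asymp M_k$. Now (\ref{size}) follows from (\ref{sand}).

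ii) Let $k\geq1$ and $\Phi,\Phi'\in\mathcal C$ with $\ell_k(\Phi)=\ell_k(\Phi')=s$. We subtract $\delta_*s\Theta/\ell_k(\Theta)$ from both. By i), $s/\ell_k(\Theta)\leq C(m(\Phi)\wedge m(\Phi'))$. So, if $\delta_*$ is small enough, both remainders are non negative and belong to $\mathcal C_{2A_1}$. Then we apply $Q_{k-1}$. By Proposition \ref{cone} we obtain two elements of $\mathcal C$ on which $\ell_{k-1}$ takes the value $(1-\delta_*)s$, and whose difference is $Q_{k-1}(\Phi-\Phi')$. By induction, $\Psi_k-\Psi_k'$ is the difference of two elements of $\mathcal C$ on which $\ell_k$ takes the value $(1-\delta_*)^{n-k}$. We conclude by (\ref{size}). $\square$

\smallskip

We now introduce the chains which approximate the densities. For $y\in\R$ and $0\leq k\leq n$ we set
\begin{equation*}
P^{n,y}_k(f)=\frac1{2\rho_n}\,\E\,\Xi\big(S_{\rho_n,y}v^f(\rho_k^4-\rho_n^4)\big),\qquad w_n(y)=\int_\R P_0^{n,y}(c)\,dc\in(0,\infty).
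\end{equation*}
For a Borel set $E$ we define the functional $\Phi^E_{\rho,z}$ by
\begin{equation*}
\Phi^E_{\rho,z}(S_{\rho,z}f)=\P(v^f(\rho^4,0)\in E).
\end{equation*}

\begin{lemma}
\label{kernel}
i) Suppose that $j<n$ and $|y-z|\leq\rho_j$, or that $j=n$ and $y=z$. Then $w_n(y)^{-1}P_k^{n,y}\circ S_{\rho_k,z}^{-1}$, $0\leq k\leq j$, is a chain at $z$.

ii) The measures $w_n(y)dy$ converge vaguely to $\mu$.

iii) If $\rho>0$ and $E\subset I(z,\rho)$ then $\Phi^E_{\rho,z}\in\mathcal C$.
\end{lemma}

\textbf{Proof}. i) The recurrence relation and the normalization follow from (\ref{Qk}) and the Markov property. The last term of the sequence is a multiple of $(Q_{j,y}\cdots Q_{n-1,y}\Xi)(\cdot+(z-y)/\rho_j)$, which is in $\mathcal C$ by Proposition \ref{cone}.

ii) Let $\zeta$ be an independent random variable with density $\frac12e^{-|y|}$. Then $y\mapsto P_0^{n,y}(f)$ is the density of
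\begin{equation*}
\xi_n^f=\<v^f(1-\rho_n^4,\rho_n^2\,\cdot)\>+\rho_n\zeta,
\end{equation*}
and $\xi_n^f\to v^f(1,0)$ in probability. The variables $\xi_n^c-c$ have exponential tails, uniformly in $n$ and $c$. So $\int\phi\,w_n=\int\E\phi(\xi_n^c)dc\to\int\phi\,d\mu$ for $\phi\in C_c(\R)$, by dominated convergence.

iii) By scaling we may take $\rho=1$ and $z=0$. Let $\phi\geq0$ be continuous with support in $(-1,1)$. By i), $f\mapsto\int\phi(y)P_0^{n,y}(f)dy$ is in $\mathcal C$ for $n\geq1$. So the limit $f\mapsto\E\phi(v^f(1,0))$ is in $\mathcal C$. This property is stable under bounded pointwise limits in $\phi$, hence it holds for $\phi=1_E$. $\square$

\section{Absolute continuity of the speed measure}
\label{sect-weight}

\subsection{An entropy estimate}

\begin{proposition}
\label{entropy}
For every $\sigma\in\mathcal S$ there exists $t\in[1,2]$ such that, for every Borel set $E$ and every $R>1$,
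\begin{equation*}
\P(v^0(t,0)\in E)\leq R|E|+\frac C{\ln R}.
\end{equation*}
\end{proposition}

\textbf{Proof}. \textbf{Step 1. Past averages}. Let $a(t,y)=\sigma^2(v^0(t,y))$ for $t\in[0,2]$, and $a(t,y)=\lambda$ for the other real $t$. This field is stationary in $y$. For $r\in\R$ we write $s=e^{-2r}$. With $L=4\Lambda/\lambda$ we define
\begin{equation*}
A^0_r(t)=\int G_{s/2}(y)a(t-s,y)dy,\qquad A^j_r(t)=\int_0^\infty Le^{-Lr'}A^{j-1}_{r-r'}(t)dr',\quad j=1,2.
\end{equation*}
These variables take values in $[\lambda,\Lambda]$ and depend only on the past up to time $t-s$. Denoting by a dot the derivative in $r$, we have $\dot A^j=L(A^{j-1}-A^j)$. We claim that
\begin{equation}
\int_\R\int_\R\E|A^1_r(t)-A^2_r(t)|^2\,dr\,dt\leq C. \label{LP}
\end{equation}
Put $\tilde a=a-\lambda$. The function $(t',y)\mapsto\int\E(\tilde a(t+t',y)\tilde a(t,0))dt$ is continuous and positive definite. By Bochner's theorem it is the Fourier transform of a positive measure $\nu(d\xi_0,d\xi_1)$ of mass at most $2\Lambda^2$. The Fourier multiplier corresponding to $A^0_r$ is $e^{-s\zeta}$, with $\zeta=i\xi_0+\xi_1^2/2$. The one corresponding to $A_r^j$ is $\psi_j(s\zeta)=\int_1^\infty e^{-s\zeta x}k_j(x)dx$, where
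\begin{equation*}
k_1(x)=\frac L2x^{-1-L/2},\qquad k_2(x)=\frac{L^2}4x^{-1-L/2}\ln x.
\end{equation*}
These are probability densities with finite mean and bounded variation. Since $\mathrm{Re}\,\zeta\geq0$, it follows that $|\psi_1-\psi_2|(s\zeta)\leq C\min(|s\zeta|,|s\zeta|^{-1})$. The left hand side of (\ref{LP}) is equal to
\begin{equation*}
\int\nu(d\xi)\int_0^\infty|\psi_1-\psi_2|^2(s\zeta)\frac{ds}{2s},
\end{equation*}
so the claim is proved. We fix $t\in[1,2]$ such that $\int\E|A^1_r(t)-A_r^2(t)|^2dr\leq C$, and we drop $t$ from the notation.

\smallskip

\textbf{Step 2. Gaussian approximations}. For $r\geq0$ let
\begin{equation*}
X_r=\int_0^{t-s}\!\!\int G_{t-t'}(y)\sigma(v^0(t',y))W(dt',dy),\qquad \kappa_r=\sqrt{s/2\pi}.
\end{equation*}
Then $X$ is a martingale which converges to $v^0(t,0)$. Since $G_s^2=(8\pi s)^{-1/2}G_{s/2}$, its bracket has derivative $\kappa_rA^0_r$. We choose the variance
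\begin{equation*}
\Sigma_r=\kappa_r\Big(A^2_r+\frac{A_r^2-A_r^1}L-\frac\lambda2\Big)\in\Big[\frac\lambda4\kappa_r,\Lambda\kappa_r\Big].
\end{equation*}
Using $\dot\kappa=-\kappa$ and the equations for $A^1$ and $A^2$, one sees that $A^0$ cancels in the sum
\begin{equation*}
\dot\Sigma_r+\kappa_rA^0_r=\kappa_r\Big(\frac\lambda2+e_r\Big),\qquad\text{where}\quad e_r=\Big(L+2+\frac1L\Big)(A_r^1-A_r^2).
\end{equation*}
Let $\gamma_\Sigma$ be the centred Gaussian density of variance $\Sigma$, and set
\begin{equation*}
\phi_r(z)=\E\gamma_{\Sigma_r}(z-X_r),\qquad J_r(z)=\E\big(e_r\gamma'_{\Sigma_r}(z-X_r)\big).
\end{equation*}
It\^o's formula gives $\dot\phi_r=\frac{\kappa_r}2(\frac\lambda2\phi_r''+J_r')$. By Schwarz's inequality, $\int J_r^2/\phi_r\leq\E(e_r^2/\Sigma_r)$.

\smallskip

\textbf{Step 3}. We now perform the usual entropy computation for Fokker--Planck equations. Locally uniformly in $r$, the functions $\phi_r$, $J_r$ and their derivatives in $z$ have Gaussian decay, and $|\ln\phi_r(z)|\leq C_r(1+z^2)$. So we may integrate by parts:
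\begin{equation*}
\frac d{dr}\int\phi_r\ln\phi_r=-\frac{\kappa_r}2\int\frac{\frac\lambda2(\phi_r')^2+J_r\phi_r'}{\phi_r}\leq\frac{\kappa_r}{4\lambda}\int\frac{J_r^2}{\phi_r}\leq\frac{\E e_r^2}{\lambda^2}.
\end{equation*}
Since $\phi_0\leq C$, Step 1 gives $\sup_r\int\phi_r\ln\phi_r\leq C$. The second moments of $\phi_r$ are bounded, so $\int\phi_r\ln^+\phi_r\leq C$ as well. Hence $\int_E\phi_r\leq R|E|+C/\ln R$. As $r\to\infty$, $\phi_r(z)dz$ converges weakly to the law of $v^0(t,0)$. This proves the statement for open sets, and outer regularity gives the general case. $\square$

\subsection{The reverse H\"older inequality}

\textbf{Proof of Theorem \ref{main} i).} \textbf{Step 1}. We check that
\begin{equation}
\mu(I(z,\rho_k))\asymp M_k(z). \label{muM}
\end{equation}
By the Markov property, $\mu(E)=\ell_k(\Phi^E_{\rho_k,z})$ for every $k$ and every Borel set $E$. So Lemma \ref{kernel} iii) and (\ref{size}) give
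\begin{equation}
\mu(E)\asymp M_k\,m(\Phi^E_{\rho_k,z})\qquad\text{if }E\subset I(z,\rho_k). \label{muE}
\end{equation}
This contains the upper bound in (\ref{muM}). By (\ref{heat}), $\E|v^f(1,0)|\leq C$ when $\|f\|\leq K_0$. So, by scaling and Chebyshev's inequality, there is a universal $j$ such that $\Phi^{E}_{\rho_{k+j},z}\geq\frac12\Theta$ for $E=I(z,\rho_k)$. Then $\mu(E)\geq\frac12\ell_{k+j}(\Theta)\geq M_k/C$. This proves (\ref{muM}). Since $M_0=2$ and $M_{k+1}\asymp M_k$, the first two relations in (\ref{RH}) hold for $\mu$.

\smallskip

\textbf{Step 2}. We prove the Harnack inequality
\begin{equation}
\P(v^z(\rho^4,0)\in E)\asymp\frac{\mu(E)}{\mu(I(z,\rho))},\qquad E\subset I(z,\rho),\quad 0<\rho\leq\varepsilon_0. \label{harnack}
\end{equation}
Choose $k$ with $\varepsilon:=\rho/\rho_k\in(\varepsilon_0^2,\varepsilon_0]$. Then $\Phi^E_{\rho_k,z}=Q\Phi^E_{\rho,z}$, where $Q$ is associated to $\varepsilon$ and to $\sigma(z+\rho_k\,\cdot)$. For $\Phi\in\mathcal C$ we have $m(Q\Phi)\asymp\Phi(0)$, by (\ref{low2}), (\ref{sand}) and (\ref{V2}). So (\ref{harnack}) follows from (\ref{muE}) and (\ref{muM}).

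\smallskip

\textbf{Step 3}. Let $I=I(z,r)$ with $r\leq\varepsilon_0/2$. We apply Proposition \ref{entropy} to $\sigma(z+r\,\cdot)$, and then (\ref{harnack}) with $\rho=t^{1/4}r\in[r,2r]$. We obtain
\begin{equation*}
\frac{\mu(E)}{\mu(I)}\leq C\Big(R\frac{|E|}{|I|}+\frac1{\ln R}\Big),\qquad E\subset I,\quad R>1.
\end{equation*}
So $\mu$ has a density $w$, and there is a universal $\eta\in(0,1)$ such that $|E|\leq\eta|I|$ implies $w(E)\leq\frac12w(I)$.

The rest is the argument of Coifman and Fefferman \cite{CF}. Let $w_I=w(I)/|I|$, and let $O_j$, $j\geq0$, be the union of the maximal dyadic subintervals $J$ of $I$ with $w_J>(2/\eta)^jw_I$. Each of them satisfies $w_J\leq2(2/\eta)^jw_I$, hence $|O_{j+1}\cap J|\leq\eta|J|$. Therefore $w(O_j)\leq2^{-j}w(I)$, while $w\leq(2/\eta)^jw_I$ almost everywhere on $I\setminus O_j$. If $(2/\eta)^{q-1}<2$, summation over $j$ gives $\int_Iw^q\leq Cw_I^{q-1}w(I)$. This is the last inequality in (\ref{RH}). For $\varepsilon_0/2<r\leq1$ we cut $I$ into a bounded number of equal intervals. $\square$

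\section{Joint densities}
\label{sect-joint}

In Sections \ref{sect-dec} and \ref{sect-proof} we work under the hypotheses of Theorem \ref{main} ii), and the constants may depend on the data listed there.

\subsection{Decoupling the points}
\label{sect-dec}

If $\D=[0,1]$ we extend $u(t,\cdot)$ to $\R$, by even reflections in the Neumann case and by periodicity otherwise. We have $G^\D_s\leq Cs^{-1/2}$ for $s\leq T$. So in all cases, for $0\leq s<t\leq T$,
\begin{equation}
u(t,y)=G_{t-s}u(s)(y)+\beta_{s,t}(y)+X_{s,t}(y), \label{split}
\end{equation}
where $|\beta_{s,t}|\leq\|b\|_\infty(t-s)$ and $X_{s,t}(y)$ is a stochastic integral over $[s,t]$ with bracket at most $C\sqrt{t-s}$.

We choose $r_0>0$ such that the intervals $J_i=I(x_i,r_0)$ are disjoint and contained in $\D$. Let $k_0$ be the first index with $\rho_{k_0}^4\leq T/2$. For $z\in\R^d$ and $k\geq k_0$ we set
\begin{equation*}
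t_k=T-\rho_k^4,\quad \E_k=\E(\,\cdot\mid\mathcal F_{t_k}),\quad f^i_k=S_{\rho_k,z_i}u(t_k,x_i+\cdot),\quad Z_k=\prod_{i=1}^d\frac{V(f_k^i)}{M_k(z_i)}.
\end{equation*}
We will use the elementary bound
\begin{equation}
\int_{\{\rho_k^2|y|>r_0/2\}}e^{-|y|}dy\leq C\rho_k^4. \label{tail}
\end{equation}

\begin{lemma}
\label{dec}
For $i=1,\ldots,d$, let $(\Psi^i_k)_k$ be a chain of length $n$ at $z_i$, and let $Y_k=\prod_i\Psi^i_k(f^i_k)$. Then, for $k_0\leq j\leq n$,
\begin{equation*}
Y_j\leq CZ_j,\qquad \E_jZ_n\leq CZ_j,\qquad |\E_jY_n-Y_j|\leq C\rho_jZ_j,
\end{equation*}
with $C$ independent of $z$, $j$ and $n$.
\end{lemma}

\textbf{Proof}. The first inequality follows from (\ref{size}).

\textbf{Step 1}. We prove that, for $k_0\leq k<n$,
\begin{equation}
|\E_kY_{k+1}-Y_k|\leq C\rho_kZ_k. \label{onestep}
\end{equation}
On an enlarged space, let $W^i$ be the white noise on $\R$ which is equal to $W$ on $J_i$ and to a fresh independent noise outside $J_i$. Then $W^1,\ldots,W^d$ are independent. Let $v^i$ solve the equation on $\R$ with no drift and with noise $W^i$, starting from $u(t_k)$ at time $t_k$. Put $g^i=S_{\rho_{k+1},z_i}v^i(t_{k+1},x_i+\cdot)$. These variables are independent given $\mathcal F_{t_k}$, so (\ref{Qk}) gives
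\begin{equation*}
\E_k\prod_i\Psi^i_{k+1}(g^i)=Y_k.
\end{equation*}
By (\ref{split}), each of $f^i_{k+1}$ and $g^i$ differs from $S_{\varepsilon_0,0}G_{1-\varepsilon_0^4}f_k^i$ by a bounded term and a stochastic integral with bounded bracket. So (\ref{V1}) and (\ref{subg}) yield
\begin{equation}
\E_k\big(V(f^i_{k+1})+V(g^i)\big)^p\leq C_pV(f^i_k)^p,\qquad p\geq1. \label{V3}
\end{equation}

The difference $D=u-v^i$ vanishes at time $t_k$ and satisfies $\E_k|D|\leq C\rho_k$ on $[t_k,t_{k+1}]\times\R$. In $J_i$ it solves (\ref{lin}) with $c=0$ and $F=b(u)$. Starting from $I(x_i,r_0/2)$, the Brownian motion leaves $J_i$ within time $\rho_k^4$ with probability at most $C\rho_k^4$. So Lemma \ref{L1} gives $\E_k|D(t_{k+1},y)|\leq C\rho_k^4$ for $|y-x_i|\leq r_0/2$. Together with (\ref{tail}) this proves
\begin{equation}
\E_k\|f^i_{k+1}-g^i\|\leq C\rho_k^3. \label{close}
\end{equation}
Finally $N(\Psi^i_{k+1})\leq C/M_k(z_i)$, and so
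\begin{equation*}
\Big|Y_{k+1}-\prod_i\Psi^i_{k+1}(g^i)\Big|\leq C\prod_i\frac{V(f^i_{k+1})+V(g^i)}{M_k(z_i)}\ \sum_i\|f^i_{k+1}-g^i\|^{1/3}.
\end{equation*}
Now (\ref{onestep}) follows from (\ref{V3}), (\ref{close}) and H\"older's inequality.

\smallskip

\textbf{Step 2}. We apply (\ref{onestep}) to the chains with last terms $V/M_n(z_i)$, for which $Y_n=Z_n$. This gives
\begin{equation*}
\E_jZ_n\leq CZ_j+C\sum_{k=j}^{n-1}\rho_k\E_jZ_k\qquad\text{for every }n\geq j.
\end{equation*}
Since $\sum\rho_k<\infty$, the discrete Gronwall lemma yields $\E_jZ_n\leq CZ_j$. Coming back to arbitrary chains, we sum (\ref{onestep}) over $k$ and obtain the last inequality. $\square$

\subsection{Gaussian bounds and H\"older continuity}
\label{sect-proof}

\textbf{Proof of Theorem \ref{main} ii).} We use Lemma \ref{dec} with the chains of Lemma \ref{kernel} i), that is, with
\begin{equation*}
Y_k=Y_k(z)=\prod_{i=1}^d\frac{P_k^{n,z_i}(u(t_k,x_i+\cdot))}{w_n(z_i)},\qquad\text{and we set}\qquad h_n(z)=\E Y_n(z).
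\end{equation*}
Then $h_n(z)\prod_iw_n(z_i)$ is the density of the vector $U_n$ with components $\<u(t_n,x_i+\rho_n^2\,\cdot)\>+\rho_n\zeta_i$, where the $\zeta_i$ are independent of each other and of $u$, with density $\frac12e^{-|y|}$. We have $U_n\to U$ in probability.

\smallskip

\textbf{Step 1. Upper bound}. We compare $f_j^i$ with the constant $-z_i/\rho_j$. By (\ref{V1}),
\begin{equation*}
\ln V(f^i_j)\leq-\rho_j^{-1}|z_i|+3\beta\rho_j^{-1}\|u(t_j,x_i+\rho_j^2\,\cdot)\|.
\end{equation*}
Moreover $M_j^{-1}\leq C^j$. Using (\ref{split}) with $s=0$ and (\ref{subg}), we get
\begin{equation*}
\E Z_j\leq\exp(-|z|\rho_j^{-1}+C_3\rho_j^{-2}).
\end{equation*}
The choice $j=k_0$ and Lemma \ref{dec} give
\begin{equation}
h_n(z)\leq C,\qquad \E Z_n\leq C\qquad\text{for all }z\text{ and all }n\geq k_0. \label{Zb}
\end{equation}
For large $|z|$ we choose $j\geq k_0$ with $\varepsilon_0|z|<2C_3\rho_j^{-1}\leq|z|$. Then $h_n(z)\leq C\E Z_j\leq C\exp(-\varepsilon_0|z|^2/4C_3)$ for every $n\geq j$.

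\smallskip

\textbf{Step 2. H\"older continuity}. Let $j\geq k_0$, $n>2j$ and $|z-z'|\leq\rho_{2j}$. By Lemma \ref{dec} and (\ref{Zb}), $|h_n(z)-\E Y_j(z)|\leq C\rho_j$, and the same holds for $z'$. By Lemma \ref{kernel} i), the points $y=z_i$ and $y=z'_i$ both give chains of length $2j$ at $z_i$. So Proposition \ref{chains} yields $|Y_j(z)-Y_j(z')|\leq C(1-\delta_*)^jZ_j$. Therefore
\begin{equation*}
|h_n(z)-h_n(z')|\leq C\big(\varepsilon_0^j+(1-\delta_*)^j\big).
\end{equation*}
Taking $j$ as large as possible, and using (\ref{Zb}) when no $j$ is admissible, we get $|h_n(z)-h_n(z')|\leq C(|z-z'|+\rho_n)^\alpha$ for all $z,z'$, with a universal $\alpha$.

By the Arzel\`a--Ascoli argument, a subsequence of $(h_n)$ converges locally uniformly to a function $h$, which satisfies the upper bound and the H\"older estimate in (\ref{hb}). Lemma \ref{kernel} ii) now shows that the law of $U$ is $h\,\mu^{\otimes d}$.

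\smallskip

\textbf{Step 3. Lower bound}. Let $\delta\in(0,1)$ be a small constant, and let $j\geq k_0$ be the first index with $\rho_j^3(1+|z|)\leq\delta$. Set $\Omega_j=\{\max_i\|f^i_j\|\leq K_0\}$. By (\ref{size}), on this event $Y_j$ and $Z_j$ are both comparable to $\prod_iM_j(z_i)^{-1}$, which is bounded below because of (\ref{muM}). So, if $\delta$ is small enough, Lemma \ref{dec} gives $\E_jY_n\geq\frac12Y_j\geq1/C$ on $\Omega_j$. Since $Y_n\geq0$, we have $h(z)\geq\P(\Omega_j)/C$.

We estimate $\P(\Omega_j)$ by means of a control. Let $\chi_i\in C_c^\infty(J_i)$ be equal to one on $I(x_i,r_0/2)$, and put
\begin{equation*}
\psi(t)=G^\D_tu_0+\frac t{t_j}\sum_i\chi_i\,(z_i-G^\D_{t_j}u_0),\qquad F=(\partial_t-\partial_y^2)\psi.
\end{equation*}
The function $F$ is supported in $\bigcup_iJ_i$, and $|F|\leq C(1+|z|)$ on $[0,t_j]$ because $t_j\geq T/2$. Let $R=(\delta\rho_j)^{-4}$, $c=R\sum_i1_{J_i}$ and $D=u-\psi$. Since $u$ has uniform Gaussian tails, Girsanov's theorem applies as in Lemma \ref{coupling}. It gives a probability $\widetilde\P$ under which $u$ has the additional drift $F-cD$ on $[0,t_j]$. Then
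\begin{equation*}
D(t,y)=\int_0^t\!\!\int_\D\Gamma_{t-s}(y,y')\big(b(u)dy'ds+\sigma(u)\widetilde W(ds,dy')\big),
\end{equation*}
where $\Gamma$ is the heat kernel of $\partial_y^2-c$ on $\D$. We have $\Gamma_s\leq Cs^{-1/2}$ and $\int\Gamma_s(y,y')dy'\leq1$. Suppose that $y\in J_i$ is at distance $r(y)$ from $\partial J_i$. Stopping the Brownian motion when it leaves $J_i$, we see that the last integral is at most $e^{-Rs}+2e^{-\sqrt R\,r(y)}$. So
\begin{equation*}
\widetilde\E D(t,y)^2\leq C\quad\text{everywhere},\qquad \widetilde\E D(t,y)^2\leq C\big(R^{-1/2}+e^{-\sqrt R\,r(y)}\big)\quad\text{in }J_i.
\end{equation*}
Since $\psi(t_j)=z_i$ on $I(x_i,r_0/2)$, these bounds and (\ref{tail}) give
\begin{equation*}
\widetilde\E\|f^i_j\|\leq C\rho_j^{-1}\big(R^{-1/4}+(1+|z|)\rho_j^4\big)\leq C\delta.
\end{equation*}
We fix $\delta$ so small that $\widetilde\P(\Omega_j)\geq\frac12$. Moreover
\begin{equation*}
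H:=H(\widetilde\P|\P)\leq\frac1{2\lambda}\widetilde\E\int_0^{t_j}\!\!\int(F-cD)^2\leq C(1+|z|^2+R^{3/2})\leq C(1+|z|^2),
\end{equation*}
because $\rho_j^{-3}\leq C(1+|z|)$. We use (\ref{E2}) with $s=16(H+1)$ and obtain $\P(\Omega_j)\geq\frac14e^{-16(H+1)}$. This is the lower bound in (\ref{hb}). $\square$

\subsection{Measurable coefficients}

\textbf{Proof of Theorem \ref{borel}.} \textbf{Step 1}. The coefficients are uniformly bounded. So the usual moment estimates for the increments of $u_n-G^\D u_0$ (see \cite{W}) are uniform in $n$, and Kolmogorov's criterion gives tightness. Let $u$ be a limit solution. By Skorokhod's theorem we may assume that $u_n\to u$ locally uniformly, almost surely.

The weights of $\sigma_n$ are bounded in $L^q_{\rm loc}$. We pass to a subsequence along which they converge weakly to some $w$. Then $w$ satisfies (\ref{RH}), by weak lower semicontinuity of the $L^q$ norm. Fix $T$ and $x_1,\ldots,x_d$. The functions $h$ associated to $u_n$ satisfy (\ref{hb}) uniformly in $n$, so they have a locally uniform limit point $h$. It follows that $U$ has the density $h(z)\prod_iw(z_i)$ and that (\ref{hb}) holds.

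\smallskip

\textbf{Step 2}. We identify the equation. Fix $t>0$ and an interior point $x$. By Remark \ref{rem}, the densities of $u_n(t,x)$ and of $u(t,x)$ are bounded in $L^q$. They also have uniform Gaussian tails. Let $q'$ be the conjugate exponent of $q$ and let $g:\R\to[\lambda,\Lambda]$ be continuous. Since $g(u_n(t,x))\to g(u(t,x))$, we have for every $K$
\begin{equation*}
\limsup_n\E|\sigma_n^2(u_n(t,x))-\sigma^2(u(t,x))|\leq C\|g-\sigma^2\|_{L^{q'}(-K,K)}+Ce^{-K^2/C}.
\end{equation*}
So the left hand side is zero. The same argument applies to the drift.

Let $\varphi$ be a smooth function with compact support in $\D$ which satisfies the boundary conditions. By dominated convergence we may pass to the limit in the martingale problem for $u_n$. We find that
\begin{equation*}
\mathcal M_t(\varphi)=\int_\D(u(t)-u_0)\varphi-\int_0^t\!\!\int_\D\big(u\varphi''+b(u)\varphi\big)
\end{equation*}
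is a continuous martingale with bracket $\int_0^t\int_\D\sigma^2(u)\varphi^2$. As in \cite{W}, $\mathcal M$ extends to an orthogonal martingale measure, $W=\sigma(u)^{-1}\mathcal M$ is a white noise, and the weak formulation implies (\ref{mild}). $\square$

\subsection{Estimates for all times}

\textbf{Proof of Corollary \ref{aronson}.} For $k\in\mathbb Z$ let $w^{(k)}$ be the density of the measure (\ref{speed}) with the time $1$ replaced by $16^k$. By scaling, the weight of $\sigma(c+2^k\,\cdot)$ is $w^{(k)}(c+2^k\,\cdot)$. We apply Theorem \ref{main} to this coefficient, with $\D=\R$, $b=0$, $u_0=0$, $d=1$, $x_1=0$ and $T\in[1,16]$. We get
\begin{equation}
p_t(c,z)=2^{-k}h_{k,t,c}(2^{-k}(z-c))\,w^{(k)}(z),\qquad 16^k\leq t\leq16^{k+1}, \label{allt}
\end{equation}
where $h_{k,t,c}$ satisfies (\ref{hb}) with a universal constant.

For $t=16^{k+1}$ we have two such formulas, one with $k$ and one with $k+1$. They show that $g_k=\ln(w^{(k+1)}/w^{(k)})$ has a continuous version, and that $|g_k(z)-g_k(c)|\leq C(2^{-k}|z-c|)^\alpha$ whenever $|z-c|\leq2^k$. So we may define
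\begin{equation*}
\bar w=w^{(0)}\exp\sum_{k\geq0}(g_k-g_k(0)).
\end{equation*}
For every $k\in\mathbb Z$, the function $\ln(\bar w/w^{(k)})$ satisfies the same continuity estimate as $g_k$, with a larger constant. Hence $\bar w$ inherits from $w^{(k)}$ the last two inequalities in (\ref{RH}), for all $r\leq2^k$. Since $w^{(k)}(I(z,2^k))\asymp2^k$, we also have
\begin{equation*}
2^{-k}w^{(k)}(z)\asymp\frac{\bar w(z)}{\bar w(I(z,2^k))}.
\end{equation*}
We insert this in (\ref{allt}) and obtain the Gaussian bounds. Finally, by (\ref{allt}), the oscillation of $\ln(p_t(c,\cdot)/\bar w)$ on a fixed bounded set tends to zero as $t\to\infty$. This gives the ratio limit. $\square$

\section{Appendix}

\subsection{The distance between two solutions}
\label{sect-L1}

\textbf{Proof of Lemma \ref{L1}.} Let $\Gamma$ be the Green function of $\partial_t-\partial_y^2+c$ in $J$ with Dirichlet conditions, so that $0\leq\Gamma\leq G$. We write $\pi_s=\exp(-\int_s^tc(r,X_r)dr)$. After subtraction of the stochastic convolution, $D$ solves a deterministic boundary value problem. So
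\begin{equation}
D(t,y)=\mathbf E\Big(\pi_\tau D(\tau,X_\tau)+\int_\tau^t\pi_sF(s,X_s)ds\Big)+\int_{t_0}^t\!\!\int_J\Gamma(t,y;s,y')(\gamma D)(s,y')W(ds,dy'). \label{A1}
\end{equation}

We regularize the noise, as in \cite{BCa}. We extend $W$ to $\R$ if necessary and set $W^n(ds,y)=\int G_{1/n}(y-y')W(ds,dy')$. Let $D^n$ solve the linear equation obtained from (\ref{A1}) by keeping the first term as it is and replacing $D\,W(ds,dy')$ by $D^n\,W^n(ds,y')dy'$ in the second one.

Convolution with $G_{1/n}$ is a contraction in $L^2(\R)$ which converges strongly to the identity. So the isometry property and Gronwall's lemma show that $\Delta_n=\E|D^n-D|^2$ is uniformly bounded, and that
\begin{equation*}
\Delta_n(t,y)\leq o(1)+2\|\gamma\|_\infty^2\int_{t_0}^t\!\!\int_JG_{t-s}^2(y-y')\Delta_n(s,y')dy'ds
\end{equation*}
for each $(t,y)$. By Fatou's lemma, $\limsup_n\Delta_n$ satisfies the same inequality without the term $o(1)$. Hence it vanishes.

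For a fixed path $X$, let $Y$ be the solution on $[\tau,t]$ of
\begin{equation*}
dY_s=(F-cY_s)(s,X_s)ds+\gamma(s,X_s)Y_s\,W^n(ds,X_s),\qquad Y_\tau=D(\tau,X_\tau).
\end{equation*}
We integrate $d(\pi_sY_s)$ and average over $B$. The stochastic Fubini theorem and the Markov property of $B$ at time $t-s$ show that $(t,y)\mapsto\mathbf EY_t$ solves the equation for $D^n$. Therefore
\begin{equation*}
D^n(t,y)=\mathbf EY_t=\mathbf E\Big(\mathcal E_{\tau,t}\,\pi_\tau D(\tau,X_\tau)+\int_\tau^t\mathcal E_{s,t}\,\pi_sF(s,X_s)ds\Big),
\end{equation*}
where $\mathcal E_{s,t}$ is the stochastic exponential of $\int_s^t\gamma(r,X_r)W^n(dr,X_r)$. For fixed $X$ the time $\tau$ is deterministic, and $\mathcal E_{s,t}$ is positive with conditional mean one given $\mathcal F_s$. So $\E(|D^n(t,y)|\mid\mathcal F_{t_0})$ is bounded by the right hand side in the statement. It remains to let $n\to\infty$. $\square$

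\subsection{An oscillating weight}
\label{sect-example}

The following example shows that $w$, and therefore $p$, may oscillate by a fixed amount over arbitrarily short intervals.

\begin{proposition}
Fix a sufficiently small $\eta>0$ and let $\sigma^2(z)=1+\eta\cos nz$. Then $w$ has period $2\pi/n$ and mean one. The mean of $w(z)\cos nz$ stays below a negative constant as $n\to\infty$.
\end{proposition}

\textbf{Proof}. By (\ref{speed}), $w$ is periodic. For a bounded function $\phi$ with period $2\pi/n$, the mean of $\phi w$ is the mean over $c$ of $\E\phi(v^c(1,0))$. So, by scaling, it is enough to take $n=1$ and to prove that $\limsup_{t\to\infty}\sup_c\E\cos v^c(t,0)<0$. We write $v=v^c$.

Let $X_r=x_0+\int_0^r\!\int g\,\sigma(v)\,dW$ with $g$ deterministic, and let $\kappa_r=\int_r^t\!\int g^2$. It\^o's formula for $e^{-\kappa_r/2}\cos X_r$ gives
\begin{equation}
\E\cos X_t=e^{-\kappa_0/2}\cos x_0-\frac\eta2\int_0^t\!\!\int g^2(r,y)e^{-\kappa_r/2}\,\E\big(\cos X_r\cos v(r,y)\big)dydr. \label{A2}
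\end{equation}
The last term is at most $\eta$ in absolute value.

We now take $X_t=v(t,0)$ and $r=t-s$. The variables $X_r\pm v(r,y)$ are again stochastic integrals of the above form. For the sum, the squared $L^2$ norm of the kernel tends to infinity with $t$. For the difference, the initial value is zero and the squared norm is at most
\begin{equation*}
\Delta(s,y)=\int_0^\infty\|G_{r'+s}-G_{r'}(\cdot-y)\|_{L^2}^2dr'<\infty.
\end{equation*}
Applying (\ref{A2}) to both, we get $\E(\cos X_r\cos v(r,y))\geq\frac12e^{-\Delta(s,y)/2}-\eta-o(1)$ as $t\to\infty$, uniformly in $c$. We insert this in (\ref{A2}) and use dominated convergence. This gives
\begin{equation*}
\limsup_{t\to\infty}\sup_c\E\cos v^c(t,0)\leq-\frac\eta2(c_1-2\eta),
\end{equation*}
where
\begin{equation*}
c_1=\frac12\int_0^\infty\!\!\int G_s^2(y)\exp\Big(-\tfrac12\sqrt{s/2\pi}-\tfrac12\Delta(s,y)\Big)dyds>0.
\end{equation*}
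It suffices to take $\eta<c_1/2$. $\square$

\end{document}
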